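# The antiferromagnetic Heisenberg chain has a unique ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spin-½ antiferromagnetic Heisenberg (XXX) chain has exactly one infinite-volume ground state. No symmetry or translation invariance is assumed. The same holds on the half-line with an arbitrary boundary field. Hence the zero-temperature correlation functions of the open chain with arbitrary, unconstrained real boundary fields converge, and the limit does not depend on the far boundary. The main tool is an exchange principle for two copies of a chain. Combined with recent work on the Haldane gap, it also gives uniqueness for the spin-1 chain.

## 1. Background and results

For a formal Hamiltonian $H$ and a local observable $A$, put $\delta(A)=[H,A]$. A state $\omega$ of the infinite system is a *ground state* if
$$\omega(A^*\delta(A))\ge0\quad\text{for all local }A. \tag{1}$$
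Every limit of finite-volume ground states satisfies (1), whatever the boundary conditions. Uniqueness therefore means that no boundary condition is felt at infinite distance.

### Previous results

**Open chains.** Multiple-integral formulas for the correlation functions were obtained for parallel boundary fields in [KKMNST]. Niccoli [Ni] extended them to XXX chains with non-parallel fields $\mathbf h_\pm$ obeying one constraint, and posed the unconstrained case as the central open problem. The constraint amounts to $(\mathbf h_+\cdot\mathbf h_-)^2=(\mathbf h_+\cdot\mathbf h_+)(\mathbf h_-\cdot\mathbf h_-)$, which forces real fields to be collinear. Later work by integrability treats constrained XXZ chains [NT] and boundary one-point functions for generic fields [B1].

**The spin-½ chain on $\mathbb Z$.** Affleck and Lieb [AL] proved in 1986 that *if* the ground state is unique, then it is gapless. Convergence is known for particular boundary conditions:

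- for periodic chains, by Kozlowski [Ko];
- for free chains of even length, by combining Aizenman–Nachtergaele [AN] with Duminil-Copin–Li–Manolescu [DLM];
- for further finite-volume states and a range of anisotropies, by Ryan [Ry].

Uniqueness has remained open. As [Ry] notes, in the whole critical XXZ regime it was known only at the free-fermion point [AM].

**The spin-1 chain.** Building on OpenAI's computer-assisted proof of the Haldane gap, Tasaki [Ta2, Theorem 2.1] proved that there is exactly one *translation-invariant* ground state $\omega_0$, and that for some $\gamma>0$
$$\omega_0(A^*\delta(A))\ge\gamma\,\big(\omega_0(A^*A)-|\omega_0(A)|^2\big)\quad\text{for all local }A. \tag{2}$$
Uniqueness among all ground states is left open there.

### New results

**Theorem A.** *The spin-½ chain $H=\sum_{j\in\mathbb Z}\boldsymbol\sigma_j\cdot\boldsymbol\sigma_{j+1}$ has exactly one ground state.*

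This state is therefore translation invariant and $SU(2)$ invariant, and it is gapless by [AL].

**Theorem B.** *For every $\mathbf h\in\mathbb R^3$, the half-infinite chain $\mathbf h\cdot\boldsymbol\sigma_1+\sum_{j\ge1}\boldsymbol\sigma_j\cdot\boldsymbol\sigma_{j+1}$ has exactly one ground state $\omega_{\mathbf h}$.*

**Corollary C.** *Let $\mathbf h_\pm\in\mathbb R^3$ be arbitrary. Let $\Phi_N$ be any normalized ground vector of*
$$\mathbf h_-\cdot\boldsymbol\sigma_1+\sum_{j=1}^{N-1}\boldsymbol\sigma_j\cdot\boldsymbol\sigma_{j+1}+\mathbf h_+\cdot\boldsymbol\sigma_N,$$
*and let $\mathcal E_N(\mathbf h_-,\mathbf h_+)$ be its energy. As $N\to\infty$ through all integers:*

1. *$\langle\Phi_N,A\Phi_N\rangle\to\omega_{\mathbf h_-}(A)$ for every local $A$. In particular, all limiting correlation functions equal those of the chain with parallel fields.*
2. *$\mathcal E_N(\mathbf h_-,\mathbf h_+)-\mathcal E_N(0,0)\to\epsilon(|\mathbf h_-|)+\epsilon(|\mathbf h_+|)$, for a function $\epsilon$ that is real-analytic on $(0,\infty)$.*

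This removes the constraint of [Ni] for all self-adjoint boundary fields. We do not rederive the integral formulas of the parallel case.

**Theorem D.** *Suppose that a translation-invariant nearest-neighbour spin chain on $\mathbb Z$ has exactly one translation-invariant ground state, and that this state satisfies (2). Then it has no other ground state. In particular, by [Ta2], the spin-1 antiferromagnetic Heisenberg chain has a unique ground state, and it is gapped.*

Theorems A and D complete the Haldane conjecture for spins ½ and 1 in its infinite-volume form: a unique gapless ground state and a unique gapped one, respectively. Only the spin-1 application depends on [Ta2] and its computer-assisted inputs.

### Idea of the proof

Any two ground states look like the vacuum in some distant windows. In those windows we cross-connect the two chains, which exchanges their middle parts. We show that this can be done at arbitrarily small energy cost. Each ground state is then locally a low-energy excitation of the other. It remains to show that low-energy excitations cannot change local expectations.

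For spin ½, both estimates come from the critical $q=4$ random-cluster model. Cross-connected copies are familiar from the replica method [CC], and the exchange is in the spirit of cluster swapping [Sh].

### Standard facts

We use the following facts [BR, §§5.3, 6.2].

- A ground state $\omega$ is stationary. In its GNS representation, with cyclic vector $\Omega$, there is a Hamiltonian $H_\omega\ge0$ with $H_\omega A\Omega=\delta(A)\Omega$.
- The vectors $A\Omega$ with $A$ local form a core for $H_\omega$. The unitaries $e^{itH_\omega}$ belong to the von Neumann algebra generated by the observables.
- For local $A$ we have $\|\delta^k(A)\|\le C_Ac^kk!$, uniformly in the volume. Thus $A(t):=e^{tH}Ae^{-tH}=\sum_k t^k\delta^k(A)/k!$ converges for small $|t|$, uniformly in the volume.

On a finite interval $\Lambda$, let $\hat H=H_\Lambda-\min\operatorname{spec}H_\Lambda$. Suppose finite-volume ground states $\omega_\Lambda$ converge to $\omega$. Then for local $A$, local $W=W^*$ and $t\ge0$,
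$$\omega_\Lambda\big(A^*e^{-t(\hat H+W)}A\big)\to\langle A\Omega,e^{-t(H_\omega+W)}A\Omega\rangle. \tag{3}$$
Indeed, the spectral measures involved are supported in $[-\|W\|,\infty)$. Their Fourier transforms converge, by norm convergence of the real-time dynamics and the Dyson series.

## 2. The exchange principle

In this section $H=\sum_jh_j$ is any translation-invariant nearest-neighbour chain, with $h_j$ acting on $\{j,j+1\}$. Translations are denoted by $\tau_x$.

Take two copies of the chain and write $X^{(2)}=X\otimes1+1\otimes X$. On the doubled chain, $\delta=[H^{(2)},\cdot\,]$. Let $s_x$ exchange the two copies of site $x$. Since $s_xs_{x+1}$ commutes with $h_x^{(2)}$, we can define
$$W_x=s_xh_x^{(2)}s_x-h_x^{(2)}=s_{x+1}h_x^{(2)}s_{x+1}-h_x^{(2)}.$$
Adding $W_x$ to $H^{(2)}$ cross-connects the copies at bond $x$. We consider two hypotheses.

**(U)** $H$ has exactly one translation-invariant ground state $\omega_0$, and it is pure.

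**(X)** For $\varphi_0=\omega_0\otimes\omega_0$, we have $\inf\operatorname{spec}(H_{\varphi_0}+W_0)\le0$.

Call a ground state $\omega$ *stable at* a local observable $A$ if for every $\varepsilon>0$ there is $K<\infty$ such that, for all local $C$,
$$|\omega(C^*AC)-\omega(A)\,\omega(C^*C)|\le\varepsilon\,\omega(C^*C)+K\,\omega(C^*\delta(C)). \tag{4}$$

**Lemma 1.** *Assume (U). For each $n$, let $\varphi_n$ be a tensor product of two states that satisfy (1) for all $A$ supported in $[2,n-1]$. Then there are $x_n\in[n/3,2n/3]$ with $\varphi_n\circ\tau_{x_n}\to\varphi_0$. If $\varphi_n=\varphi$ for all $n$, then also*
$$\varphi(A\,\tau_{x_n}(C))\to\varphi(A)\varphi_0(C)\quad\text{for all local }A,C.$$

Here states on subsets of $\mathbb Z$ are extended to $\mathbb Z$ arbitrarily.

*Proof.* Let $\omega_n$ be one of the two factors, and choose $x$ uniformly in $[n/3,2n/3]$. The law of $\omega_n\circ\tau_x$ is a probability measure on the compact metrizable state space. The barycentre of any limit law is a translation-invariant ground state, so it is $\omega_0$. Since $\omega_0$ is pure, the limit law is the point mass at $\omega_0$. Both factors thus converge in probability, and we can choose $x_n$ that works for both.

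For the second claim we may take $A\ge0$. Every limit point of $C\mapsto\varphi(A\tau_{x_n}(C))$ is a positive functional dominated by $\|A\|\varphi_0$. Since $\varphi_0$ is pure, it is a multiple of $\varphi_0$. Taking $C=1$ identifies the multiple. ∎

**Proposition 2 (exchange principle).** *Assume (U) and (X).*

*(a) Consider $H$ on $\mathbb Z$, or $\sum_{j\ge1}h_j$ on the half-line plus a self-adjoint term at site 1. If one ground state $\omega$ is stable at $A$, then $\omega'(A)=\omega(A)$ for every ground state $\omega'$.*

*(b) Let $E_N(u,v)$ be the ground energy on $[1,N]$ with self-adjoint one-site terms $u$ at site 1 and $v$ at site $N$. As $N,M\to\infty$,*
$$E_N(u,v)+E_M(u',v')-E_N(u',v)-E_M(u,v')\to0.$$

*Proof.* Fix $\kappa>0$. By (X) and the core property, there is a local $B$ on the doubled chain with
$$\varphi_0(B^*B)=1,\qquad\varphi_0(D)<\kappa,\qquad\text{where } D:=B^*\delta(B)+B^*W_0B.$$
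Write $B_x$ and $D_x$ for the translates.

(a) Put $\varphi=\omega\otimes\omega'$. Inequality (4) holds for $\varphi$ and $A\otimes1$ with the same constants. To see this, write $C(\Omega\otimes\Omega')=\sum_iC_i\Omega\otimes\psi_i$ with $C_i$ local and $\psi_i$ orthonormal. Then sum (4) over $i$ and use $H_{\omega'}\ge0$.

On $\mathbb Z$, take $x\ll0\ll y$ and set
$$S=\prod_{x<j\le y}s_j,\qquad C=SB_xB_y.$$
Since $SH^{(2)}S-H^{(2)}=W_x+W_y$, we obtain
$$C^*C=B_x^*B_x\,B_y^*B_y,\qquad C^*(A\otimes1)C=(1\otimes A)\,C^*C,$$
$$C^*\delta(C)=D_x\,B_y^*B_y+B_x^*B_x\,D_y.$$
Insert these in (4). Let $y\to\infty$ and then $x\to-\infty$, along the sequences given by Lemma 1 and its mirror image. The result is
$$|\omega'(A)-\omega(A)|\le\varepsilon+2K\kappa.$$
Let $\kappa\to0$ and then $\varepsilon\to0$. On the half-line, use $C=\big(\prod_{1\le j\le y}s_j\big)B_y$ instead.

(b) Let $\Psi$ be a product of ground vectors for the data $(N,u,v)$ and $(M,u',v')$. Choose $x$ by Lemma 1 with $n=\min(N,M)$. Use $\big(\prod_{1\le j\le x}s_j\big)B_x\Psi$ as a trial vector for the pair of chains with $u$ and $u'$ interchanged. Its Rayleigh quotient is
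$$E_N(u,v)+E_M(u',v')+\frac{\langle\Psi,D_x\Psi\rangle}{\langle\Psi,B_x^*B_x\Psi\rangle}.$$
The last term tends to $\varphi_0(D)<\kappa$. This proves one inequality, and interchanging $u$ and $u'$ proves the other. ∎

**Proof of Theorem D.** By (2), $\omega_0$ is pure and has the split property ([Ma]; see [Ta1, Theorem 2.4]). This means that its GNS space factorizes as $\mathcal K_L\otimes\mathcal K_R$, with the observables of $(-\infty,0]$ acting on $\mathcal K_L$ and those of $[1,\infty)$ on $\mathcal K_R$. Purity gives (U).

In the doubled representation, let $S$ exchange the two factors $\mathcal K_L$. Then $S$ implements the exchange of the copies on $(-\infty,0]$. So $SH_{\varphi_0}S$ and $H_{\varphi_0}+W_0$ implement the same dynamics. By irreducibility,
$$SH_{\varphi_0}S=H_{\varphi_0}+W_0+c$$
for a real constant $c$. Conjugate once more by $S$ and use $SW_0S=-W_0$. This gives $2c=0$, so (X) holds.

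Finally, for a unit vector $\psi=C\Omega$, (2) bounds the norm of the component of $\psi$ orthogonal to $\Omega$ by $(\langle\psi,H_{\omega_0}\psi\rangle/\gamma)^{1/2}$. Hence
$$|\langle\psi,A\psi\rangle-\omega_0(A)|\le4\|A\|\big(\langle\psi,H_{\omega_0}\psi\rangle/\gamma\big)^{1/2}.$$
So $\omega_0$ is stable at every local $A$, and Proposition 2(a) applies. ∎

For the gapless spin-½ chain we must prove stability, (U) and (X) by other means.

## 3. The random-cluster representation

Put $e_j=\frac12(1-\boldsymbol\sigma_j\cdot\boldsymbol\sigma_{j+1})$ and $p=\frac12(1+\sigma_1^z)$. Up to a global rotation, a factor 2 and additive constants, our Hamiltonians are
$$H=-\sum_{j\in\mathbb Z}e_j\quad\text{(line)},\qquad H=-gp-\sum_{j\ge1}e_j\quad\text{(half-line)},$$
with $g=|\mathbf h|$. On the line we set $g=0$. Unless stated otherwise, finite intervals $[a,b]$ have $a$ odd and $b$ even, with $a=1$ on the half-line.

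### Loops and clusters

We recall the representation of [AN, ADW], with a boundary field added. After rotating the even spins by $\pi$ about the $y$ axis,
$$e_j=\sum_{c,c'=\pm}|cc\rangle\langle c'c'|=\tfrac12\big(1+\sigma_j^x\sigma_{j+1}^x-\sigma_j^y\sigma_{j+1}^y+\sigma_j^z\sigma_{j+1}^z\big). \tag{5}$$

Draw a vertical time line at each site. *Column $j$* is the strip between lines $j$ and $j+1$. Let $\rho$ be the Poisson process of *rungs*, with intensity 1 in each column, and of *marks*, with intensity $g$ on line 1. For a configuration $\eta$, let $\Pi(\eta)$ be the time-ordered product with a factor $e_j$ for each rung in column $j$ and a factor $p$ for each mark. Then
$$e^{-\beta H_\Lambda}\propto\int\Pi(\eta)\,\rho(d\eta).$$

A rung reconnects its two lines into a cap and a cup. With periodic time the lines form loops. Each loop carries a constant colour $\pm$, and a mark forces the colour $+$. Thus $\operatorname{Tr}\Pi(\eta)=2^{\#\text{unmarked loops}}$. Let $\mathbb P=\mathbb P_{\Lambda,\beta}$ be the probability measure proportional to $\operatorname{Tr}\Pi(\eta)\,\rho(d\eta)$.

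Paint the odd columns black and the rest white. A rung in an odd column is a *cut* of that column. A rung in an even column is a *bridge* joining the two adjacent black columns. The loops are the boundary circles of the resulting black surface, and we call its components *clusters*.

A planar surface with $k$ components and $\ell$ boundary circles has Euler characteristic $2k-\ell$. Here the Euler characteristic is also $\#\text{cuts}-\#\text{bridges}$ plus a constant. Moreover, all marks of a cluster lie on a single loop, namely the one facing the white region to the left of line 1. So $\mathbb P$ has density proportional to
$$w(\eta)=2^{\#\text{bridges}-\#\text{cuts}}\;4^{\#\text{unmarked clusters}}\;2^{\#\text{marked clusters}}. \tag{6}$$

### Comparison of boundary conditions

A *box* is a set $R=[a,b]\times(t_-,t_+)$. Its boundary $\partial R$ consists of its top, its bottom, column $b-1$ and, on the line only, column $a$. The *free* measure $\nu_R^0$ has density (6) with clusters counted inside $R$. The *wired* measure $\nu_R^1$ counts all clusters meeting $\partial R$ as one marked cluster.

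Write $\eta\le\eta'$ if $\eta'$ is obtained from $\eta$ by adding bridges and marks and removing cuts. The Holley–Preston criterion ([GK]; see [Bj, §2.2] for this order) compares two laws through the factors by which their densities change when a point is inserted. Suppose that, whenever $\eta\le\eta'$, the factor of the first law at $\eta$ is at most that of the second at $\eta'$ for a bridge or a mark, and at least that for a cut. Then the second law stochastically dominates the first.

Joining two black points multiplies the cluster weights in (6) by:

- $1$ if the points are already connected;
- $\frac12$ if they lie in two distinct marked clusters;
- $\frac14$ otherwise.

A cut is the inverse of a joining. Adding a mark multiplies the weight by $1$ if the cluster is already marked and by $\frac12$ if not. The joining and marking factors increase when connections or marks are added. This gives two facts.

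**(i)** In any system with weight (6) that contains $R$, the conditional law in $R$ given the outside lies between $\nu_R^0$ and $\nu_R^1$. As $R$ exhausts space-time, $\nu_R^0$ increases to a limit $\nu^0$ and $\nu_R^1$ decreases to a limit $\nu^1$.

**(ii)** Inserting any point multiplies $w$ by a factor in $[\frac12,2]$. So the conditional law in any bounded region, given the rest, is dominated under inclusion by the Poisson process of doubled intensity. Its density relative to $\rho$ is at least $c\,2^{-\#\text{points}}$, where $c>0$ depends only on the total intensity of the region.

We say that the model is *mixing* if $\nu^0=\nu^1=:\nu$. Suppose this holds. Let $F$ depend only on a bounded region and be polynomially bounded in the number of points there. Then for every $\varepsilon>0$ there is a box $R$ such that
$$\big|\mathbb E[F\mid\eta\text{ outside }R]-\nu(F)\big|\le\varepsilon\quad\text{a.s., in every system containing }R. \tag{7}$$
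Indeed, under a monotone coupling, the probability of a disagreement in the region is bounded by the differences of the expected numbers of points of each type. By (i), these differences tend to zero uniformly. Fact (ii) gives uniform integrability.

**Lemma 3.** *Let $g=0$. Consider the half-line, or the line with the intensity in column 0 changed to any $\lambda\in[0,1]$. Then $\nu_R^1(R_0\leftrightarrow\partial R)\to0$ for every fixed box $R_0$, and the model is mixing.*

Here $\leftrightarrow$ denotes connection by a cluster.

*Proof.* For $\lambda=1$, (6) is the space-time random-cluster model with $q=4$, cut rate $\frac12$ and bridge rate $2$. By [DLM, §1.3], which extends [DST], the infinite-volume wired measure has no infinite cluster when $q\in[1,4]$ and the bridge rate is $q$ times the cut rate. This gives the first claim for $\lambda=1$.

Lowering $\lambda$ lowers the wired measure, by the Holley–Preston criterion. At $\lambda=0$ the line splits into two independent half-lines. So the first claim holds in all cases.

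Mixing follows by the usual argument. Condition $\nu_R^1$ on the union of the clusters meeting $\partial R$. The remaining configuration has the free law on the complement, which is dominated by the restriction of $\nu_R^0$. So for every increasing event $\mathcal A$ in $R_0$,
$$\nu_R^1(\mathcal A)\le\nu_R^0(\mathcal A)+\nu_R^1(R_0\leftrightarrow\partial R).\qquad∎$$

## 4. From mixing to arbitrary quantum states

A general quantum state has no positive loop representation, so (7) does not apply to it directly. The next lemma turns conditional estimates into operator-norm bounds, which apply to all vectors.

Throughout this section we assume mixing. We work on the homogeneous line, or on the half-line with a fixed $g\ge0$.

Let $G=SU(2)$ if $g=0$, and let $G$ be the group of rotations about the $z$ axis if $g>0$. In both cases $G$ acts on the original spins. Let $\mathfrak B$ be the unital algebra generated by the $e_j$, and also by $p$ if $g>0$.

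Then $\mathfrak B$ is the algebra of all $G$-invariant local observables. For $SU(2)$ this is Schur–Weyl duality, since $1-e_j$ is a transposition. For $g>0$, every invariant matrix unit is a permutation of sites times a diagonal projection.

Let $\omega_\Lambda$ be the $\beta\to\infty$ limit of the Gibbs state on $\Lambda$. Fix a limit point $\omega_*$ of $\omega_\Lambda$ as $\Lambda$ grows. It is a $G$-invariant ground state.

For a function $F$ of the configuration in $\Lambda\times(0,d)$, define
$$T_F=c\int F(\eta)\,\Pi(\eta)\,\rho(d\eta),$$
with $c$ chosen so that $T_1=e^{-d\hat H}$.

**Lemma 4.** *Let $s\ge0$. Suppose that for all large $\beta$,*
$$\mathbb E\big[\,|F|\ \big|\ \eta\text{ outside }\Lambda\times(-s,d+s)\big]\le\kappa\quad\text{a.s.}$$
*Then $\|e^{-s\hat H}T_Fe^{-s\hat H}\|\le\kappa$.*

*Proof.* Let $X=e^{-s\hat H}T_Fe^{-s\hat H}$. Its adjoint is the same kind of operator for the time-reflected complex conjugate of $F$, which satisfies the same hypothesis. With $\beta=2n(d+2s)$,
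$$\|X\|^{2n}\le\operatorname{Tr}(X^*X)^n=\operatorname{Tr}(e^{-\beta\hat H})\;\mathbb E[F_1\cdots F_{2n}].$$
Here the $F_i$ are copies of these two functions, centred in $2n$ disjoint time slabs of length $d+2s$. Conditioning on the outside of one slab at a time gives $\mathbb E|F_1\cdots F_{2n}|\le\kappa^{2n}$. Also $\operatorname{Tr}e^{-\beta\hat H}\le2^{|\Lambda|}$. Let $n\to\infty$. ∎

Let $A=O_n\cdots O_1$ be a word in the generators of $\mathfrak B$. Count the $n$-tuples of points of $\eta$ of types $O_1,\dots,O_n$ at times $0<t_1<\dots<t_n<d$. Let $F_{A,d}\ge0$ be this count, multiplied by $n!/d^n$ and divided by the product of the $n$ intensities. The Poisson expansion gives
$$T_{F_{A,d}}=e^{-d\hat H}A_d,\qquad A_d=\frac{n!}{d^n}\int_{0<t_1<\dots<t_n<d}O_n(t_n)\cdots O_1(t_1)\,dt. \tag{8}$$
For small $d$ we have $\|A_d-A\|\le C_Ad$, uniformly in $\Lambda$ and in the position of $A$.

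**Lemma 5 (stability).** *The state $\omega_*$ is stable at every $A\in\mathfrak B$. For a word $A$ and small $d$,*
$$|\omega_*(A)-\nu(F_{A,d})|\le C_Ad. \tag{9}$$

*Proof.* By linearity we may assume that $A$ is a word. Let $\Lambda_k$ exhaust the lattice, and let $\psi_k$ be unit vectors with $\langle\psi_k,\hat H\psi_k\rangle\to0$. Then $\|e^{-t\hat H}\psi_k-\psi_k\|\to0$ for each $t\ge0$.

First let $F$ be local with $0\le F\le M$, and let $z$ be a limit point of $\langle\psi_k,T_F\psi_k\rangle$. Apply (7) and Lemma 4, with $s$ arbitrarily large, to both $F$ and $M-F$. Since $T_F+T_{M-F}=Me^{-d\hat H}$, we get
$$|z|\le\nu(F),\qquad|M-z|\le M-\nu(F).$$
These two discs meet in a single point, so $z=\nu(F)$.

Now let $F=F_{A,d}$. By (ii) and Lemma 4 with $s=0$, we have $\|T_{(F-M)_+}\|\to0$ as $M\to\infty$, uniformly in $\Lambda$. So again $\langle\psi_k,T_F\psi_k\rangle\to\nu(F)$.

By (8), every limit point of $\langle\psi_k,A\psi_k\rangle$ lies within $C_Ad$ of $\nu(F_{A,d})$, for every small $d$. Hence all sequences of this kind have one and the same limit. Taking the $\psi_k$ to be ground vectors shows that the limit is $\omega_*(A)$. This proves (9).

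It follows that for each $\varepsilon>0$ there is $\kappa>0$ with the following property: in all large $\Lambda$, a unit vector with $\langle\psi,\hat H\psi\rangle\le\kappa$ has $|\langle\psi,A\psi\rangle-\omega_*(A)|\le\varepsilon$. So for every vector $\psi$,
$$|\langle\psi,(A-\omega_*(A))\psi\rangle|\le\varepsilon\|\psi\|^2+\frac{2\|A\|}{\kappa}\langle\psi,\hat H\psi\rangle.$$
Take $\psi=C\Phi$, average over an orthonormal basis of ground vectors $\Phi$, and let $\Lambda$ grow. This gives (4). ∎

**Lemma 6 (no symmetry breaking).** *A ground state that agrees with $\omega_*$ on $\mathfrak B$ equals $\omega_*$. Moreover, $\omega_*$ is pure.*

*Proof.* Let $A$ be a matrix unit in the $\sigma^z$ basis, on an interval $I$, that changes the total $\sigma^z$ of the original spins. Steps 1 and 2 show that
$$A\Omega\perp\ker H_{\omega_*}. \tag{10}$$

*Step 1: a bound by a connection probability.* Cut the loops at $I\times\{0\}$ and $I\times\{t\}$. Let $J_t$ be the event that an unmarked arc joins these two segments. We claim that
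$$\frac{\operatorname{Tr}\big(e^{-(\beta-t)\hat H}A^*e^{-t\hat H}A\big)}{\operatorname{Tr}e^{-\beta\hat H}}\le\mathbb P(J_t). \tag{11}$$
The insertions prescribe the colour at each end of each arc. So the number of admissible colourings of $\eta$ is at most $\operatorname{Tr}\Pi(\eta)$.

Orient the loops upwards on odd lines and downwards on even lines. The change of total $\sigma^z$ at time 0 is the sum of the colours of the arcs leaving $I\times\{0\}$, minus the sum for the arcs entering it. Arcs from this segment to itself cancel. Among the other arcs, equally many leave and enter. If $J_t$ fails, they are all marked and have colour $+$, so the change is zero. There is then no admissible colouring, which proves (11).

*Step 2: the connection probability is small on average.* We show that
$$\lim_{n\to\infty}\ \limsup_\Lambda\ \limsup_{\beta\to\infty}\ \frac1n\sum_{i=1}^n\mathbb P(J_{i+1/2})=0. \tag{12}$$
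For $g=0$ this follows from (i) and Lemma 3, because an arc runs along a cluster.

For $g>0$, take $I=[1,r]$. Follow the loop from one of the $2r$ arc ends at time 0, stopping at the first mark. Let $U_i$ be the event that this path enters $[1,r]\times(i,i+1)$. Let the cell $Q_i$ consist of the marks, and the rungs in columns $1,\dots,r-1$, at times in $(i,i+1)$.

Fix a small $\theta>0$. Call $i$ *regular* if the rung times of column $r$ in $(i,i+1)$, together with $i$ and $i+1$, are pairwise more than $\theta$ apart. By (ii), $i$ is irregular with probability at most $C\theta$. Regularity, the event $U_i$, and the point and direction of first entry are all determined by the configuration outside $Q_i$.

Suppose that $U_i$ occurs and $i$ is regular. The path enters on some line $j\le r$. Ahead of it lies a time window of length $\theta$, inside $(i,i+1)$, with no rung of column $r$.

Consider the event that $Q_i$ consists of exactly one rung in each of the columns $j-1,\dots,1$ and one mark, all in this window. If the path enters upwards, require their successive times to satisfy $t_1>t_2<t_3>\cdots$. If it enters downwards, reverse the inequalities. On this event the path zigzags to line 1 and stops at the mark. By (ii), the event has conditional probability at least $c=c(\theta,r,g)>0$.

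The path stops only once, so $\sum_i\mathbb P(U_i,\ i\text{ regular})\le1/c$. The average in (12) is therefore at most $2r\big(C\theta+1/(cn)\big)$. Letting $n\to\infty$ and then $\theta\to0$ proves (12).

The squared norm of the projection of $A\Omega$ onto $\ker H_{\omega_*}$ is at most $\langle A\Omega,e^{-tH_{\omega_*}}A\Omega\rangle$ for every $t\ge 0$. So (3), (11) and (12) give (10).

*Step 3: invariance.* Let $\omega$ be a ground state that agrees with $\omega_*$ on $\mathfrak B$. Then $\int_G\omega\circ\gamma\,d\gamma=\omega_*$. Let $A^T$ be the average of the real-time evolution of $A$ over $[0,T]$. By stationarity, Cauchy–Schwarz, (10) and the mean ergodic theorem,
$$\int_G|\omega\circ\gamma(A)|^2d\gamma=\int_G|\omega\circ\gamma(A^T)|^2d\gamma\le\omega_*\big((A^T)^*A^T\big)\xrightarrow[T\to\infty]{}0.$$
By continuity, $\omega\circ\gamma(A)=0$ for every $\gamma\in G$ and every such $A$. Thus each $\omega\circ\gamma$ is invariant under rotations about the $z$ axis. Hence $\omega$ is $G$-invariant and equals its average $\omega_*$.

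*Step 4: purity.* A state dominated by a multiple of $\omega_*$ is given by a vector $X\Omega$ with $X$ in the commutant. Since $X$ commutes with $e^{itH_{\omega_*}}$, this vector has zero energy and defines a ground state. Inequality (4) extends from the core to $X\Omega$, so this state agrees with $\omega_*$ on $\mathfrak B$. By Step 3 it equals $\omega_*$. ∎

## 5. Proof of Theorem A

On the line, mixing holds by Lemma 3, so Section 4 applies.

**Lemma 7.** *Hypothesis (U) holds, with $\omega_0=\omega_*$.*

*Proof.* Translation-invariant ground states exist, by averaging. Let $\omega$ be one of them. By Lemma 6, it suffices to show that $\omega(A)=\omega_*(A)$ for every word $A$.

First, in every interval $\Lambda$,
$$\omega(\hat H)\le4. \tag{13}$$
To see this, sum (1) over the operators $|\Phi\rangle\langle i|$, where $\Phi$ is a ground vector on $\Lambda$ and $i$ runs over an orthonormal basis. The interior bonds contribute $-\omega(\hat H)$. Each of the two boundary bonds contributes at most 2, since $0\le e_j\le2$.

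Fix a small $d$ and $\varepsilon>0$. Put $F=F_{A,d}$ and choose $R=[a,b]\times(-s,d+s)$ as in (7). Let $\Lambda$ consist of $n$ consecutive disjoint translates of $[a,b]$, with corresponding boxes $R_1,\dots,R_n$. Let $\bar F$, $\bar A$ and $\bar A_d$ be the averages of the $n$ corresponding translates of $F$, $A$ and $A_d$.

Condition on the outside of $\Lambda\times(-s,d+s)$, and reveal $R_1,\dots,R_n$ in turn. By (7), the conditional mean of each successive translate of $F$ is within $\varepsilon$ of $\nu(F)$. By (ii), the martingale differences have bounded second moments. Hence
$$\mathbb E\big[(|\bar F-\nu(F)|-\varepsilon)_+\ \big|\ \text{outside}\big]\le Cn^{-1/2},$$
with $C$ independent of $n$.

Split $\bar F-\nu(F)$ into its truncation to $[-\varepsilon,\varepsilon]$ and the remainder. Apply Lemma 4 to the first part with $s=0$, and to the second with the chosen $s$. Let $P$ be the spectral projection of $\hat H$ onto $[0,L]$. By (8),
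$$\|P(\bar A_d-\nu(F))P\|\le e^{dL}\big(\varepsilon+Ce^{2sL}n^{-1/2}\big).$$
We have $\omega(\bar A)=\omega(A)$, and $\omega(1-P)\le4/L$ by (13). Using Cauchy–Schwarz and (9), and letting $n\to\infty$, we get
$$|\omega(A)-\omega_*(A)|\le8\|A\|L^{-1/2}+2C_Ad+e^{dL}\varepsilon.$$
Let $\varepsilon\to0$, then $d\to0$, then $L\to\infty$. ∎

**Lemma 8.** *Hypothesis (X) holds.*

*Proof.* On two copies of $\Lambda$, write $H_\Lambda^{(2)}=H_c-V$ with $V=e_0^{(2)}$. Put $V'=s_0Vs_0$, so that $H_\Lambda^{(2)}+W_0=H_c-V'$. Take an integer $T$, an interval $\Lambda\supset[-T,T]$ and $\beta\ge2T$. For $\lambda\in[0,1]$ define
$$Z(\lambda)=\operatorname{Tr}\big(e^{-(\beta-T)H_\Lambda^{(2)}}e^{-T(H_c-\lambda V)}\big),$$
and define $Z'(\lambda)$ in the same way with $V'$ in place of $V$. Then $Z(0)=Z'(0)$.

The loop expansion of $Z$ lives on two cylinders. The expansion of $Z'$ lives on the surface obtained by slitting both cylinders along $\{\frac12\}\times[0,T]$ and gluing the slits crosswise. With its four ends capped, this surface is a double cover of the sphere branched at two points, so it is a sphere. The branch points lie in a white column. The Euler-characteristic argument of Section 3 therefore applies, and both expansions have weight (6).

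Each expansion has two *seams*, that is, copies of column 0 with intensity $\lambda$ during $[0,T]$. Away from its endpoints, each seam has a neighbourhood identical to a box in the model of Lemma 3.

The derivative $\partial_\lambda\log Z$ equals $\lambda^{-1}$ times the expected number of rungs on the seams, and likewise for $Z'$. By (ii), both derivatives lie in $[0,4T]$.

Fix $\lambda>0$ and apply (7) to the number of rungs in each unit interval of a seam. For a given accuracy, only a bounded number of these intervals are too close to the endpoints. So $T^{-1}\partial_\lambda\log Z$ and $T^{-1}\partial_\lambda\log Z'$ have the same limit as $T\to\infty$, uniformly in $\Lambda$ and $\beta$. Integrating over $\lambda$, by dominated convergence,
$$\log\big(Z'(1)/Z(1)\big)=o(T)\quad\text{uniformly in }\Lambda\text{ and }\beta.$$

Now let $\beta\to\infty$, and then let $\Lambda$ grow along the sequence defining $\omega_*$. By (3), in the GNS representation of $\varphi_0$,
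$$\langle\Omega,e^{-T(H_{\varphi_0}+W_0)}\Omega\rangle=e^{o(T)}.$$
This would be impossible if $\inf\operatorname{spec}(H_{\varphi_0}+W_0)>0$. ∎

**Proof of Theorem A.** By Lemmas 5, 7 and 8 and Proposition 2(a), every ground state agrees with $\omega_*$ on $\mathfrak B$. By Lemma 6 it equals $\omega_*$. ∎

## 6. Boundary fields

**Lemma 9.** *The half-line model is mixing for every $g>0$.*

The strategy of deducing uniqueness from differentiability of a free energy follows the Ising arguments of [LM, FP].

*Proof.*

*Step 1: the boundary energy is analytic.* Let $E_N(g)$ be the ground energy of $-gp-\sum_{j=1}^{N-1}e_j$, for $N$ of either parity. By Proposition 2(b), the sequence $E_N(g)-E_N(0)$ is Cauchy. Call its limit $f(g)$. In particular, even and odd $N$ give the same limit.

We use the quantum Lee–Yang theorem [As, SF]: if $J^z\ge|J^x|,|J^y|$ and $\operatorname{Re}z_j>0$ for all $j$, then
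$$\operatorname{Tr}\exp\Big(\sum_{j,\alpha}J^\alpha\sigma_j^\alpha\sigma_{j+1}^\alpha+\sum_jz_j\sigma_j^z\Big)\ne0.$$
It applies here by (5). Let $z_j\to0$ for $j\ne1$. By Hurwitz's theorem, the partition function $Z_{N,\beta}(g)$ has no zero in $\operatorname{Re}g>0$.

The Taylor coefficients of $Z_{N,\beta}$ are nonnegative, so
$$|Z_{N,\beta}(g)|\le Z_{N,\beta}(|g|)\le e^{\beta|g|}Z_{N,\beta}(0).$$
Thus $(Z_{N,\beta}(g)/Z_{N,\beta}(0))^{1/\beta}$ is holomorphic on the right half-plane and bounded by $e^{|g|}$. Let $\beta\to\infty$ and then $N\to\infty$. By Vitali's theorem, $e^{-f}$ is real-analytic on $(0,\infty)$, and hence so is $f$.

*Step 2: the free and wired measures come from even and odd chains.* Let $R=[1,b]\times(-t,t)$. We compare its two measures with the Poisson expansion of $\langle\xi,e^{-2tH_{[1,N]}}\xi\rangle$ for two choices of $N$ and $\xi$.

- Take $N=b$, and let $\xi$ be the product of $\sum_c|cc\rangle$ over the pairs $(1,2),\dots,(b-1,b)$. The black columns are then closed off at the top and bottom. The resulting law is $\nu_R^0$.
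- Take $N=b-1$, and let $\xi$ be $|+\rangle$ at site 1 times the product over $(2,3),\dots,(b-2,b-1)$. The black columns are then joined at the top and bottom, and the line issuing from site 1 has colour $+$. The resulting law is $\nu_R^1$, apart from the cuts in column $b-1$, which are independent of the rest.

In both cases $\operatorname{Tr}\Pi(\eta)\le2^N\langle\xi,\Pi(\eta)\xi\rangle$, as one sees by colouring $+$ every line that meets the top or bottom. So $\operatorname{Tr}e^{-2tH}\le2^N\langle\xi,e^{-2tH}\xi\rangle$ for all $t$, and $\xi$ is not orthogonal to the ground space (compare [ADW]). Hence $e^{-tH}\xi$, normalized, tends to a ground vector $\Phi_N$ as $t\to\infty$.

Let $\omega^0$ and $\omega^1$ be limit points of these vector states along even and odd $N$ respectively. Pass to the limit as in (8), using (ii) for uniform integrability. We find that under $\nu^i$, for $i=0,1$:

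- the rungs in column $j$ have density $\omega^i(e_j)$;
- the marks have density $g\,\omega^i(p)$;
- $n$-tuples of marks at small times $0<t_1<\dots<t_n$ have density $g^n\omega^i(p(t_n)\cdots p(t_1))$.

*Step 3: the marks have the same law.* The variational principle gives
$$E_N(g')\le E_N(g)-(g'-g)\langle\Phi_N,p\,\Phi_N\rangle.$$
So $f(g')\le f(g)-(g'-g)\,\omega^i(p)$ for all $g'>0$. Since $f$ is differentiable, $\omega^0(p)=\omega^1(p)=-f'(g)$.

Because $\nu^0\le\nu^1$ and the mark densities agree, the marks coincide almost surely under a monotone coupling. The analytic functions $\omega^i(p(t_n)\cdots p(t_1))$ therefore agree on an open set. Comparing Taylor coefficients, $\omega^0$ and $\omega^1$ agree on the unital algebra $\mathfrak D$ generated by $\{\delta^k(p):k\ge0\}$. By the Leibniz rule, $\delta(\mathfrak D)\subset\mathfrak D$.

*Step 4: $\mathfrak D$ contains every $e_j$.* Suppose $P$ and $Q$ are projections with $PQP=\kappa P$ and $0<\kappa<1$. Put
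$$X=(1-Q)[P,Q]Q=(1-Q)PQ,\qquad\text{so that}\qquad X^*=-Q[P,Q](1-Q).$$
Then $X^*X=(1-\kappa)QPQ$ and $XX^*=\kappa(1-Q)P(1-Q)$. Therefore
$$P=X+X^*+\frac{X^*X}{1-\kappa}+\frac{XX^*}{\kappa},$$
and $P$ is a polynomial in $Q$ and $[P,Q]$.

Apply this with $P=e_1/2$, $Q=p$ and $\kappa=\frac12$. Since $[e_1,p]=-\delta(p)$, we get $e_1\in\mathfrak D$.

Now suppose $e_1,\dots,e_j\in\mathfrak D$. Then
$$[e_{j+1},e_j]=-\delta(e_j)-[e_{j-1},e_j]\in\mathfrak D,$$
where $e_{j-1}$ is read as $gp$ if $j=1$. Taking $P=e_{j+1}/2$, $Q=e_j/2$ and $\kappa=\frac14$ gives $e_{j+1}\in\mathfrak D$.

Hence $\omega^0(e_j)=\omega^1(e_j)$ for all $j$. The ordered measures $\nu^0\le\nu^1$ have the same density of points of every type, so they are equal. ∎

**Proof of Theorem B.** By Lemmas 3 and 9, the half-line model is mixing for every $g\ge0$. By Lemma 5, its state $\omega_*$ is stable on $\mathfrak B$. The bulk interaction satisfies (U) and (X), so by Proposition 2(a) every ground state agrees with $\omega_*$ on $\mathfrak B$. By Lemma 6 it equals $\omega_*$. ∎

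**Proof of Corollary C.** Every limit point of the states $\langle\Phi_N,\cdot\,\Phi_N\rangle$ is a half-line ground state with field $\mathbf h_-$. By Theorem B it is $\omega_{\mathbf h_-}$. Compactness then gives convergence of the whole sequence.

By Proposition 2(b),
$$\mathcal E_N(\mathbf h_-,\mathbf h_+)+\mathcal E_N(0,0)-\mathcal E_N(\mathbf h_-,0)-\mathcal E_N(0,\mathbf h_+)\to0.$$
Rotation and reflection symmetry, together with Step 1 of Lemma 9, give the second statement with $\epsilon(g)=2f(g)+g$. ∎

## References

- [ADW] M. Aizenman, H. Duminil-Copin, S. Warzel, *Dimerization and Néel order in different quantum spin chains through a shared loop representation*, Ann. Henri Poincaré 21 (2020) 2737.
- [AL] I. Affleck, E. H. Lieb, *A proof of part of Haldane's conjecture on spin chains*, Lett. Math. Phys. 12 (1986) 57.
- [AM] H. Araki, T. Matsui, *Ground states of the XY-model*, Commun. Math. Phys. 101 (1985) 213.
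- [AN] M. Aizenman, B. Nachtergaele, *Geometric aspects of quantum spin states*, Commun. Math. Phys. 164 (1994) 17.
- [As] T. Asano, *Theorems on the partition functions of the Heisenberg ferromagnets*, J. Phys. Soc. Japan 29 (1970) 350.
- [B1] *Boundary one-point functions in the open XXZ spin chain with generic integrable boundaries*, arXiv:2610.27062.
- [Bj] J. E. Björnberg, *Graphical representations of Ising and Potts models*, arXiv:1011.2683.
- [BR] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed., Springer, 1997.
- [CC] P. Calabrese, J. Cardy, *Entanglement entropy and quantum field theory*, J. Stat. Mech. (2004) P06002.
- [DLM] H. Duminil-Copin, J.-H. Li, I. Manolescu, *Universality for the random-cluster model on isoradial graphs*, Electron. J. Probab. 23 (2018); arXiv:1711.02338.
- [DST] H. Duminil-Copin, V. Sidoravicius, V. Tassion, *Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$*, Commun. Math. Phys. 349 (2017) 47.
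- [FP] J. Fröhlich, C.-E. Pfister, *Semi-infinite Ising model II*, Commun. Math. Phys. 112 (1987) 51.
- [GK] H.-O. Georgii, T. Küneth, *Stochastic comparison of point random fields*, J. Appl. Probab. 34 (1997) 868.
- [KKMNST] N. Kitanine, K. K. Kozlowski, J. M. Maillet, G. Niccoli, N. A. Slavnov, V. Terras, *Correlation functions of the open XXZ chain I*, J. Stat. Mech. (2007) P10009.
- [Ko] K. K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, Commun. Math. Phys. 357 (2018) 1009.
- [LM] J. L. Lebowitz, A. Martin-Löf, *On the uniqueness of the equilibrium state for Ising spin systems*, Commun. Math. Phys. 25 (1972) 276.
- [Ma] T. Matsui, *Boundedness of entanglement entropy and split property of quantum spin chains*, Rev. Math. Phys. 25 (2013); arXiv:1109.5778.
- [Ni] G. Niccoli, *Correlation functions for open XXX spin 1/2 quantum chains with unparallel boundary magnetic fields*, arXiv:2105.07992.
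- [NT] G. Niccoli, V. Terras, *Correlation functions for open XXZ spin 1/2 quantum chains with unparallel boundary magnetic fields*, J. Phys. A 55 (2022).
- [Ry] K. Ryan, *The spin-1/2 Heisenberg XXZ chain and the Lorentz mirror model with loop weight 2*, arXiv:2608.21306.
- [SF] M. Suzuki, M. E. Fisher, *Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models*, J. Math. Phys. 12 (1971) 235.
- [Sh] S. Sheffield, *Random surfaces*, Astérisque 304 (2005).
- [Ta1] H. Tasaki, *The Lieb–Schultz–Mattis theorem: a topological point of view*, in *The Physics and Mathematics of Elliott Lieb*, vol. 2, EMS Press, 2022; arXiv:2202.06243.
- [Ta2] H. Tasaki, *On the uniqueness of translation-invariant ground states of the $S=1$ Heisenberg and $J$–$D$ antiferromagnetic chains*, arXiv:2610.34330.
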